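\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\TW}{\mathrm{TW}}

\title{A Uniform Berry--Esseen Theorem for the Phase Transitions
in the ASEP and Stochastic Six-Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the asymmetric simple exclusion process (ASEP) and the stochastic
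six-vertex model under generalized step Bernoulli initial data of any rank, with
any densities, at any point outside the frozen region. We show that the
Kolmogorov distance between the normalized current and an explicit distribution
$F_{\ba}$ is of exact order $\sigma^{-1}$, where $\sigma$ is the scale of the
fluctuations. The constants depend only on the asymmetry. The $F_{\ba}$ form a
compact family that contains the Tracy--Widom, Baik--Ben Arous--P\'ech\'e and
finite GUE laws. As consequences, we establish the finite GUE regime in the full
range predicted by Aggarwal and Borodin, find its space-time limit, and identify
all limit laws when the rank is allowed to grow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the fluctuations of the current in two models of the
Kardar--Parisi--Zhang (KPZ) class. Section \ref{Models} describes the models,
Section \ref{Context} reviews what is known about them, and Section
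\ref{Results} states our results.

\subsection{The Models and Their Initial Data}\label{Models}

In the \emph{ASEP}, particles on $\mathbb Z$ jump right at rate $R$ and left at
rate $L$, and jumps to occupied sites are suppressed. We take $R>L>0$ with
$R-L=1$, and put $q=L/R$. The \emph{current} $J_t(x)$ counts the particles
strictly to the right of $x\in\mathbb Z$ at time $t>0$.

In the \emph{stochastic six-vertex model}, up-right paths enter
$\mathbb Z_{>0}^2$ from the left and never share an edge. A path arriving alone
at a vertex goes straight with probability $\delta_1$ if it came from below, and
with probability $\delta_2$ if it came from the left; otherwise it turns. We take
$0<\delta_1<\delta_2<1$, and put $q=\delta_1/\delta_2$ and
$\kappa=(1-\delta_1)/(1-\delta_2)$. For integers $x\ge0$ and $t\ge1$, the
\emph{current} $\mathfrak H(x,t)$ counts the paths that pass from column $x$ to
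column $x+1$ in the first $t$ rows.

\emph{Generalized step Bernoulli initial data} \cite{AB} of rank $m\ge0$, with
densities $b_1,\dots,b_m\in(0,1)$, is produced by $m$ auxiliary columns, whose
vertical edges may carry any number of paths. Every row feeds one path into the
first column. Consider a vertex of the $j$-th column at which $k$ paths arrive
from below. It emits a path to the right with probability $b_j$ if a path arrives
from the left, and with probability $(1-q^k)b_j$ otherwise. The remaining paths
go up. When the last column emits a path in row $i$, that path enters the
six-vertex model in row $i$; for the ASEP, a particle is placed at $1-i$. Rank
$0$ is step initial data, and rank $1$ is step Bernoulli initial data.

\subsection{Context and Background}\label{Context}

Tracy--Widom fluctuations under step initial data were proved in \cite{TW1} for
the ASEP and in \cite{BCG} for the six-vertex model. Tracy and Widom \cite{TW2}
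also found a phase transition for the ASEP in rank $1$. Aggarwal and Borodin
\cite{AB} treated both models in each fixed rank $m$, with all densities close to
a common value $b$. Along the direction $x/t=\eta$, they obtained Tracy--Widom
fluctuations when $\eta$ exceeds a critical value $\theta$, the Baik--Ben
Arous--P\'ech\'e laws \cite{BBP} near $\theta$, and the top eigenvalue of an
$m\times m$ GUE matrix below $\theta$. The last statement required equal
densities and a lower bound on $\eta$ (for the ASEP, $\eta>-b$). They predicted
that this bound is unnecessary, and suggested approaching the question through
Borodin's matching with Schur measures \cite{B}. We follow that suggestion.

Since then, Aggarwal, Corwin and Hegde \cite{ACH1,ACH2} have proved that both
models converge to the KPZ fixed point for general initial data. This describes
fluctuations of order $t^{1/3}$ at the level of processes. It gives no rate, and
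it does not concern fluctuations of larger order.

Rates of convergence to the Tracy--Widom law are known for several determinantal
models; see \cite{EK,BJ,Bo}. In these works the argument $s$ of the distribution
function is bounded below, and the usual trace norm estimates deteriorate as
$s\to-\infty$. We know of no sharp rate for the current of the ASEP or the
six-vertex model, even under step initial data. Perturbations of growing rank
were studied for random matrices by P\'ech\'e \cite{P}. Deformations of the Airy
kernel by summable sequences of parameters are due to Borodin and P\'ech\'e
\cite{BP}; see also \cite{D}. The family below is a variant of theirs, in which
only the cubes of the parameters need be summable.

\subsection{Results}\label{Results}

Let $\W$ consist of the rays $\{re^{\pm\pi\ii/5}:r\ge1/2\}$, joined by the arc of
$|z|=1/2$ through $1/2$. Let $\V$ consist of the rays
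$\{re^{\pm2\pi\ii/3}:r\ge1/2\}$, joined by the arc through $-1/2$. Both contours
are oriented upward.

\begin{definition}\label{laws}
Let $\Omega$ be the set of sequences $\ba=(a_1\ge a_2\ge\cdots\ge0)$ with
$\sum a_j^3\le1$. It is compact in the product topology. For $\ba\in\Omega$, set
\begin{align}
\Phi_{\ba}(z)&=e^{z^3/3}\prod_{j\ge1}
\frac{\exp(-a_jz-a_j^2z^2/2-a_j^3z^3/3)}{1-a_jz},\notag\\
\mathcal K_{\ba}(u,u')&=\frac1{(2\pi\ii)^2}\int_{\W}\int_{\V}
\frac{\Phi_{\ba}(w)}{\Phi_{\ba}(v)}\,e^{-uw+u'v}\,\frac{dv\,dw}{w-v},
\label{kernel}
\end{align}
and let $F_{\ba}(s)=\det(\mathrm{Id}-\mathcal K_{\ba})_{L^2(s,\infty)}$, defined
by its Fredholm series.
\end{definition}

Each $F_{\ba}$ is a distribution function (Proposition \ref{properties}), and
$F_{\mathbf 0}$ is the GUE Tracy--Widom distribution $F_{\TW}$. Suppose that
$\ba$ has exactly $n$ nonzero entries, and write $\mathsf p_k=\sum a_j^k$. If
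$\mathsf p_3=1$, then $F_{\ba}$ is the law of
\begin{equation}\label{gue}
\lambda_{\max}\big(\mathsf p_2^{1/2}\,\mathbf G_n
-\mathsf p_2\diag(a_1^{-1},\dots,a_n^{-1})\big)-\mathsf p_1,
\end{equation}
where $\mathbf G_n$ is an $n\times n$ GUE matrix with density proportional to
$\exp(-\operatorname{tr}\mathbf G_n^2/2)$. If $\tau=1-\mathsf p_3>0$, then
completing the cube in $\Phi_{\ba}$ gives
\begin{equation}\label{bbp}
F_{\ba}(s)=F_{\mathrm{BBP};\mathbf c}
\Big(\tau^{-1/3}\Big(s+\mathsf p_1+\frac{\mathsf p_2^2}{4\tau}\Big)\Big),\qquad
c_j=\tau^{1/3}\Big(\frac{\mathsf p_2}{2\tau}-\frac1{a_j}\Big).
\end{equation}
Here $F_{\mathrm{BBP};\mathbf c}$ is the Baik--Ben Arous--P\'ech\'e law, whose
kernel is \eqref{kernel} with $e^{z^3/3}\prod_j(z+c_j)^{-1}$ in place of
$\Phi_{\ba}$ and with the poles to the right of the contours.

\begin{definition}\label{parameters}
Put $\beta_j=b_j/(1-b_j)$, and let $\mathcal B$ be the multiset
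$\{q^{-k}\beta_j:1\le j\le m,\ k\ge0\}$. For $0<z<\inf\mathcal B$, define
\[
\M(z)=-\sum_{\beta\in\mathcal B}\frac z{\beta-z}+
\begin{cases}
\dfrac{tz}{(1+z)^2}-\dfrac{xz}{1+z}&\text{for the ASEP},\\[2ex]
\dfrac{tz}{1+z}-\dfrac{xz}{\kappa+z}&\text{for the six-vertex model}.
\end{cases}
\]
We call $(x,t)$ \emph{frozen} if $\M$ has no critical point. Otherwise
$(1+z)^2\M'(z)$ has negative derivative, so the critical point $z_*$ is unique
and is a nondegenerate maximum. In that case we set
\[
\mu=\M(z_*),\qquad \sigma=\Big(-\frac{z_*^2\M''(z_*)}2\Big)^{1/3},\qquad
\ba=\Big(\frac{z_*}{\sigma(\beta-z_*)}\Big)_{\beta\in\mathcal B},
\]
with $\ba$ listed in nonincreasing order, and $\ba=\mathbf 0$ if $m=0$.
\end{definition}

We will see that $\ba\in\Omega$. For $m\ge1$, a point is frozen exactly when
$\M'(0)\le0$. For the ASEP this means $x\ge t-\sum_{\mathcal B}\beta^{-1}$, which
is the region beyond the leading particles. Our main result is the following.

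\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Consider either
model, with any $q\in(0,1)$, any rank $m\ge0$ and any densities $b_j\in(0,1)$.
Let $H$ be the current at a point $(x,t)$ that is not frozen. Then
\[
\frac1{C(1+\sigma)}\le\sup_{s\in\mathbb R}
\bigg|\PP\Big[\frac{\mu-H}\sigma\le s\Big]-F_{\ba}(s)\bigg|
\le\frac{CK_q}\sigma,\qquad K_q=\frac1{1-q}\log\frac2{1-q}.
\]
\end{thm}

For example, under step initial data and along a ray in the rarefaction fan, the
distance to $F_{\TW}$ is of exact order $t^{-1/3}$.

To state the consequences, let $\M_\eta$ denote the function $\M$ for $m=0$,
$t=1$ and $x=\eta$. Let $z_\eta$, $\mu_\eta$, $f_\eta$ be the corresponding values
of $z_*$, $\mu$, $\sigma$. Fix $b\in(0,1)$, and put $\beta=b/(1-b)$,
$\chi=b(1-b)$ and $\Lambda=b+\kappa(1-b)$. Define $\theta$ by
$\M_\theta'(\beta)=0$. For $\eta<\theta$, put $\mu'_\eta=\M_\eta(\beta)$ and
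$f'_\eta=(\beta\M_\eta'(\beta))^{1/2}$. Explicitly,
\begin{align*}
\theta&=1-2b,&\mu'_\eta&=\chi-b\eta,&(f'_\eta)^2&=\chi(\theta-\eta)
&&\text{(ASEP)},\\
\theta&=\Lambda^2/\kappa,&\mu'_\eta&=b-b\eta/\Lambda,&
(f'_\eta)^2&=\chi(1-\eta/\theta)&&\text{(six-vertex)}.
\end{align*}
Let $H_T$ be the current at $(\lfloor\eta T\rfloor,T)$. For the six-vertex model
it is understood that $\eta\ge0$.

\begin{cor}\label{fixed}
Fix the jump parameters and the rank $m\ge1$, and let $T\to\infty$.
\begin{enumerate}
\item Fix densities with minimum $b$. Fix $\eta\in(\theta,1)$ for the ASEP, or
$\eta\in(\theta,\kappa)$ for the six-vertex model. Then the law of
$(\mu_\eta T-H_T)/(f_\eta T^{1/3})$ is within Kolmogorov distance $O(T^{-1/3})$
of $F_{\TW}$.
\item Suppose $\eta\to\theta$ and
$f_\theta T^{1/3}(1-\beta_j/z_\eta)\to c_j\in\mathbb R$ for each $j$. Then the law
of $(\mu_\eta T-H_T)/(f_\theta T^{1/3})$ converges to
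$F_{\mathrm{BBP};\mathbf c}$.
\item Fix any $\eta<\theta$ and $1\le r\le m$. Suppose $T^{1/2}(b_j-b)$ tends to
$d_j\in\mathbb R$ for $j\le r$, and to $+\infty$ for $j>r$. Then, in law,
\[
\frac{\mu'_\eta T-H_T}{f'_\eta T^{1/2}}\longrightarrow
\lambda_{\max}\big(\mathbf G_r-\chi^{-1}f'_\eta\diag(d_1,\dots,d_r)\big).
\]
\end{enumerate}
\end{cor}

Part 2 is the critical regime of \cite{AB}. Part 3 with all $b_j=b$ is the
prediction made there. We next let the rank vary.

\begin{cor}\label{growing}
The following hold for either model.
\begin{enumerate}
\item Along any sequence of parameters with $\sigma/K_q\to\infty$, the laws of
$(\mu-H)/\sigma$ are tight. The limits that arise in this way are exactly the
$F_{\ba}$ with $\ba\in\Omega$.
\item The Kolmogorov distance from the law of $(\mu-H)/\sigma$ to $F_{\TW}$ is at
most $C(K_q/\sigma+a_1)$. If $m\ge1$ and the densities are equal, then
$a_1\le m^{-1/3}$.
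\item Fix the jump parameters, $b_j=b$ and $\eta<\theta$, and let $m\to\infty$
with $m=o(T)$. Then $H_T$ has Tracy--Widom fluctuations, with
$\sigma\sim f'_\eta T^{1/2}m^{-1/6}$ and
$\mu=\mu'_\eta T-(2+o(1))f'_\eta(mT)^{1/2}$.
\end{enumerate}
\end{cor}

Thus $m\approx T^\gamma$ gives the fluctuation exponent $1/2-\gamma/6$, and every
exponent between $1/3$ and $1/2$ occurs. Finally, we describe the third regime in
space and time. For independent standard Brownian motions $B_j$, let
\[
\mathcal L(u)=\max_{0=u_0\le\cdots\le u_m=u}\ \sum_{j=1}^m
\big(B_j(u_j)-B_j(u_{j-1})\big).
\]
This process has the law of the top eigenvalue of an $m\times m$ Hermitian
Brownian motion \cite{OY}.

\begin{thm}\label{process}
Fix the jump parameters, $m\ge1$ and $b_1=\cdots=b_m=b$. Let $H_T(x,t)$ be the
current at $(\lfloor xT\rfloor,\lfloor tT\rfloor)$. Put $u(x,t)=\theta t-x$ for
the ASEP, and $u(x,t)=t-x/\theta$ for the six-vertex model. On the region $t>0$,
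$x<\theta t$ (with $x>0$ for the six-vertex model), we have
\[
\frac{t\mu'_{x/t}T-H_T(x,t)}{(\chi T)^{1/2}}\longrightarrow\mathcal L(u(x,t))
\]
in finite-dimensional distributions.
\end{thm}

We do not treat frozen points or multi-point limits in growing rank, and we do
not claim that $K_q$ is optimal as $q\to1$.

Section \ref{Schur} compares $H$ with the edge of a Schur measure, and Section
\ref{Limits} studies the $F_{\ba}$. The rest of the proof has two main
ingredients. Section \ref{Stability} shows that our determinants are stable under
perturbation, uniformly down the left tail. The idea is to imitate a complex
perturbation by many small extra parameters $a_j$. For real values of these, the
determinant is a small probability, and analyticity carries this bound to complex
values. This is in the spirit of the polynomial method of \cite{CGTV}. Section
\ref{Analysis} constructs descent contours that serve all ranks and densities at
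once. Section \ref{Proofs} completes the proofs.

Unless stated otherwise, $c$ and $C$ are positive absolute constants that may
change from line to line.

\section{Observables Through Schur Measures}\label{Schur}

In this section we work with the six-vertex model, so $H=\mathfrak H(x,t)$. Let
$\varrho$ be the specialization of the symmetric functions given by
\[
\sum_{n\ge0}h_n(\varrho)u^n=(1-u/\kappa)^{-x}\prod_{\beta\in\mathcal B}(1+u/\beta).
\]
Sample a partition $\lambda$ with probability proportional to
$s_\lambda(1^t)s_\lambda(\varrho)$, and put
\[
\mathcal X=\mathbb Z_{\ge0}\setminus\{\lambda_i+t-i:1\le i\le t\},\qquad
X=\min\mathcal X=t-\ell(\lambda).
\]

\begin{prop}[{\cite[Corollary 4.4]{B}}]\label{matching}
For every $u\in\mathbb R$,
\begin{equation}\label{match}
\EE\prod_{k\ge0}\frac1{1+q^{H+k-u}}=\EE\prod_{a\in\mathcal X}\frac1{1+q^{a-u}}.
\end{equation}
\end{prop}

To obtain this form from \cite{B}, take both Macdonald parameters equal to $q$
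and all $u_y=1$. Take $(s,\xi)=(q^{-1/2},q^{-1/2}\kappa)$ in the six-vertex
columns, and $(s,\xi)=(-q^{l/2},q^{-l/2}\beta_j)$ in the $j$-th auxiliary column.
This gives \eqref{match} with $\mathcal B$ restricted to $k<l$, and with the
emission probability $b_j$ replaced by $b_j+(1-b_j)q^{k+l}$. As $l\to\infty$, the
laws of $H$ and $\lambda$ converge to the ones above.

For finite complex measures $\mathfrak m,\mathfrak n$ on $\mathbb C$ whose
supports are a positive distance apart, define
\begin{equation}\label{D}
\D(\mathfrak m,\mathfrak n)=\sum_{k\ge0}\frac{(-1)^k}{k!^2}\int
\Big(\det\Big[\frac1{w_i-v_j}\Big]_{i,j=1}^k\Big)^2
\prod_{i=1}^k\mathfrak m(dw_i)\,\mathfrak n(dv_i).
\end{equation}
The series converges absolutely by Hadamard's inequality. Given a $w$-contour, a
$v$-contour and a function $h$, we write $\D[h]$ for \eqref{D} with
$\mathfrak m=h(w)\,dw/2\pi\ii$ and $\mathfrak n=h(v)^{-1}dv/2\pi\ii$. This is
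unchanged by an affine change of variable, or by multiplying $h$ by a nonzero
constant. Set
\[
g(z)=\frac{(1+z/\kappa)^x}{(1+z)^t}\prod_{\beta\in\mathcal B}\frac1{1-z/\beta},
\qquad\text{so that}\qquad \frac{zg'(z)}{g(z)}=-\M(z).
\]

\begin{lem}\label{determinant}
For $n\in\mathbb Z$ we have $\PP[X\ge n]=\D[z^ng(z)]$, where both contours are
positively oriented simple closed curves. The $v$-contour encloses $0$ but not
$-\kappa$. The $w$-contour encloses the $v$-contour and $-1$, but no point of
$\mathcal B$.
\end{lem}

\begin{proof}
First suppose that $\inf\mathcal B>1$. By \cite[Theorem 2]{O}, the set
$\{\lambda_i-i\}_{i\ge1}$ is determinantal with kernel
\[
\frac1{(2\pi\ii)^2}\oint\!\!\oint\frac{I(v)}{I(w)}\frac{w^j}{v^{i+1}}
\frac{dv\,dw}{v-w},\qquad I(z)=(1-z^{-1})^t\sum_{k\ge0}h_k(\varrho)z^k,
\]
over circles $1<|w|<|v|<\min(\kappa,\inf\mathcal B)$. The complement of this set
has kernel $\mathbf 1_{i=j}$ minus this one, and the residue at $v=w$ is
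$\mathbf 1_{i=j}$. Exchange the circles, shift the indices by $t$, and change the
signs of $v$ and $w$. Up to conjugation by $(-1)^a$, the kernel of $\mathcal X$
becomes
\[
\mathcal K(a,a')=\frac1{(2\pi\ii)^2}\oint\!\!\oint\frac{g(w)}{g(v)}
\frac{w^{a'}}{v^{a+1}}\frac{dv\,dw}{w-v}.
\]
The contours can be deformed to those in the statement, and $\mathcal K(a,a')=0$
for $a<0$. Hence $\PP[X\ge n]=\det(\mathrm{Id}-\mathcal K)_{\ell^2(\{a<n\})}$.

This identity holds without the assumption $\inf\mathcal B>1$. To see this,
replace $\mathcal B$ by $u\mathcal B$ with $u\ge1$, and fix a $w$-contour avoiding
$[\inf\mathcal B,\infty)$. The right side is a finite determinant, analytic in
$u$. The left side is a ratio of two everywhere convergent power series in $1/u$
with nonnegative coefficients. The two sides agree for large $u$, and so at $u=1$.

Now take the $v$-contour to be a small circle and expand the determinant in its
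Fredholm series. Since $\sum_{a<n}w^av^{-a-1}=(w/v)^n(w-v)^{-1}$, the $k$-th term
is
\[
\frac{(-1)^k}{k!}\int\det\Big[\frac1{w_i-v_j}\Big]\prod_{i=1}^k
\frac{w_i^ng(w_i)}{v_i^ng(v_i)}\frac{dv_i\,dw_i}{(2\pi\ii)^2(w_i-v_i)}.
\]
Symmetrizing over the $v_i$ gives \eqref{D}.
\end{proof}

\section{The Limiting Distributions}\label{Limits}

In this section and the next, $\D[h]$ is taken over $\W$ and $\V$. We write
$\D_r[h]$ when both contours are restricted to $|z|\le r$. Note that
$\Re w\ge\frac45|w|$ on $\W$ and $\Re v\le-\frac12|v|$ on $\V$.

\subsection{Preliminary Estimates}

Put $\Phi_s(z)=\Phi_{\ba}(z)e^{-sz}$. The last step in the proof of Lemma
\ref{determinant}, with an integral in place of the sum, gives
$F_{\ba}(s)=\D[\Phi_s]$. The convergence needed here follows from the next
estimate.

Let $\varpi=(1-\sum a_j^3)\delta_0+\sum a_j^3\delta_{a_j}$, which is a probability
measure on $[0,1]$. Then $(\log\Phi_{\ba})'(z)=z^2\int(1-az)^{-1}\varpi(da)$. So,
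for $z=re^{\ii\alpha}$,
\begin{equation}\label{radial}
\frac d{dr}\log|\Phi_{\ba}(z)|
=r^2\int\frac{\cos3\alpha-ar\cos2\alpha}{|1-az|^2}\,\varpi(da).
\end{equation}
This is at most $-cr^2/(1+r)$ for $\alpha=\pi/5$, and at least $cr^2/(1+r)$ for
$\alpha=2\pi/3$. Hence $|\Phi_{\ba}|$ on $\W$ and $|\Phi_{\ba}|^{-1}$ on $\V$ are
at most $Ce^{-c|z|^2}$. Let $S_0$ be a sufficiently large absolute constant. For
$S\ge S_0$ and $s\ge-S$, it follows that
\begin{equation}\label{decay}
|\Phi_s(z)|^{\pm1}\le e^{-(s+S)/4}\,e^{S^3/2-2|z|},
\end{equation}
with the upper sign on $\W$ and the lower sign on $\V$.

Call $(\mathfrak m,\mathfrak n)$ \emph{$S$-tame} if $\mathfrak m$ is carried by
$\W$, $\mathfrak n$ is carried by $\V$, and both have densities at most
$e^{S^3-|z|}$ in modulus with respect to arclength. The following lemma is proved
in Appendix \ref{Fredholm}. The power $10$ is unimportant; we only need it to be
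finite.

\begin{lem}\label{tame}
Let $S\ge S_0$, and let $(\mathfrak m,\mathfrak n)$ be $S$-tame. Then
$|\D(\mathfrak m,\mathfrak n)|\le e^{S^{10}}$. Suppose further that
$\mathfrak m',\mathfrak n'$ have total variation at most $\epsilon\le e^{-2S^3}$,
and that the supports of $|\mathfrak m|+|\mathfrak m'|$ and
$|\mathfrak n|+|\mathfrak n'|$ are at distance at least $1/4$. Then
\[
|\D(\mathfrak m+\mathfrak m',\mathfrak n+\mathfrak n')
-\D(\mathfrak m,\mathfrak n)|\le\epsilon\,e^{S^{10}}.
\]
\end{lem}

\subsection{Tails and Monotonicity}

\begin{prop}\label{properties}
The function $F_{\ba}(s)$ is continuous on $\Omega\times\mathbb R$, and is a
distribution function in $s$. Moreover,
\begin{align}
F_{\ba}(-s)+1-F_{\ba}(s)&\le Ce^{-cs}&&\text{for }s\ge0,\label{tails}\\
0\le\D\Big[\Phi_s\prod_{i=1}^k(1-\epsilon_iz)^{-1}\Big]&\le F_{\ba}(s)
&&\text{for }s\in\mathbb R,\ \epsilon_1,\dots,\epsilon_k\in[0,1].
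\label{monotone}
\end{align}
\end{prop}

\begin{proof}
Since $a_j\le j^{-1/3}$, the function $\Phi_{\ba}(z)$ is continuous in $\ba$ for
each $z\in\W\cup\V$. By \eqref{decay}, dominated convergence and Lemma
\ref{tame}, the determinants in the statement are continuous in $(\ba,s)$.

We use the Br\'ezin--Hikami--Johansson formula \cite[Proposition 2.3]{J}. After a
linear change of variable and a conjugation, it states the following. For
$\tau>0$ and $e_j\ge1$, the eigenvalues of
$\tau^{1/2}\mathbf G_n-\tau\diag(e_1,\dots,e_n)$ are determinantal, with the
kernel \eqref{kernel} in which $\Phi_{\ba}$ is replaced by
$e^{-\tau z^2/2}\prod_j(1-z/e_j)^{-1}$. The usual contours are a loop around the
poles and a vertical line; the Gaussian factor lets us deform them to $\W$ and
$\V$.

Let $\Omega_0$ be the set of finitely supported $\ba\in\Omega$ with
$\mathsf p_3=1$. For $\ba\in\Omega_0$, we have
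$\Phi_{\ba}=e^{-\mathsf p_1z-\mathsf p_2z^2/2}\prod_j(1-a_jz)^{-1}$, which proves
\eqref{gue}. The determinant in \eqref{monotone} is then the corresponding
probability for a larger matrix, which has the one in \eqref{gue} as a principal
submatrix. This gives \eqref{monotone} on $\Omega_0$. The set
$\{(A,s):\lambda_{\max}(A)\le s\}$ is convex, so $F_{\ba}$ is log-concave by
Pr\'ekopa's theorem \cite{Pr}.

The set $\Omega_0$ is dense: keep $a_1,\dots,a_n$, append $n$ equal entries to
make $\mathsf p_3=1$, and reorder. Hence \eqref{monotone} holds on $\Omega$, and
every $F_{\ba}$ is nondecreasing, log-concave and $[0,1]$-valued. The bound
$1-F_{\ba}(s)\le Ce^{-s/4}$ follows from \eqref{decay} and Lemma \ref{tame}, by
perturbing the zero measures.

We claim that $F_{\ba}\not\equiv1$. This is known for $\ba=\mathbf0$, so let
$a_1>0$. We have $\mathcal K_{\ba}(u,u)=\int_u^\infty A(r)B(r)\,dr$, where
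\[
A(r)=\frac1{2\pi\ii}\int_{\W}\Phi_{\ba}(w)e^{-rw}dw,\qquad
B(r)=\frac1{2\pi\ii}\int_{\V}\frac{e^{rv}}{\Phi_{\ba}(v)}\,dv
\]
are entire. Move $\W$ just past the first pole $1/a_1$. This shows that
$A(r)e^{r/a_1}$ is a nonzero polynomial plus $o(1)$ as $r\to+\infty$, so
$A\not\equiv0$. By \eqref{radial}, $1/\Phi_{\ba}$ has Gaussian decay in the
sectors $\pi/2\le|\arg v|\le2\pi/3$. So $\V$ can be moved to the imaginary axis,
and $B\not\equiv0$ by Fourier inversion.

Therefore $\int_s^\infty\mathcal K_{\ba}(u,u)\,du\ne0$ for some $s$. Approximate
$\ba$ from $\Omega_0$, and let $\mathcal N$ count the shifted eigenvalues in
\eqref{gue} that exceed $s$. Then $\EE\mathcal N$ converges to this nonzero
integral, and $\EE\mathcal N^2$ stays bounded by \eqref{decay}. Since
$\PP[\mathcal N\ge1]\ge(\EE\mathcal N)^2/\EE\mathcal N^2$, we get $F_{\ba}(s)<1$.

By compactness, there are $s_0$ and $\delta>0$ with $F_{\ba}(s_0)\le1-\delta$ for
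all $\ba$. There is also $s_1>s_0$ with $F_{\ba}(s_1)\ge1-\delta/2$ for all $\ba$.
Log-concavity now gives $F_{\ba}(s)\le e^{-c(s_0-s)}$ for $s\le s_0$.
\end{proof}

\section{Stability in the Left Tail}\label{Stability}

Lemma \ref{tame} loses a factor $e^{S^{10}}$ at $s=-S$. In this section we remove
that loss for holomorphic perturbations of $\Phi_s$. Throughout,
$r_1=S^{11}$ and $r_2=S^{70}$.

\begin{lem}\label{harnack}
Let $S\ge S_0$ and $s=-S$. Suppose $h$ is holomorphic on $|z|\le r_2$, with
$h(0)=0$ and $|h|\le1$. Then $|\D_{r_1}[\Phi_se^h]|\le Ce^{-cS}$.
\end{lem}

\begin{proof}
Let $k=\lceil S^{11}\rceil$, and let $P$ be the Taylor polynomial of $e^{-h}$ of
degree $k$. Cauchy's estimates give $|P-e^{-h}|\le4^{-k}$ on $|z|\le r_2/4$. So
$P$ has no zeros there, and $P(z)=\prod_{i=1}^k(1-\epsilon_iz)$ with complex
$|\epsilon_i|\le4/r_2$. By \eqref{decay} and Lemma \ref{tame},
\[
|\D_{r_1}[\Phi_se^h]-\D_{r_1}[\Phi_s/P]|\le C4^{-k}e^{S^3+S^{10}}\le e^{-S}.
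\]
It remains to bound
$f(\epsilon_1,\dots,\epsilon_k)=\D_{r_1}[\Phi_s\prod_i(1-\epsilon_iz)^{-1}]$ when
all $|\epsilon_i|\le4/r_2$.

Put $\rho=1/(2kr_1)$. On the polydisc $|\epsilon_i|\le\rho$, the product
$\prod_i|1-\epsilon_iz|$ lies in $[1/2,2]$ for $|z|\le r_1$. Hence $f$ is
holomorphic there, and $|f|\le M:=e^{S^{10}}$.

Now let $\epsilon_i\in[0,\rho]$ be real. On all of $\W\cup\V$ we have
$|1-\epsilon_iz|^{\pm1}\le e^{C\rho|z|}$, and $Ck\rho\le1$. So the untruncated
measures are $S$-tame, and truncating them at $r_1$ changes $\D$ by at most
$Ce^{S^3-r_1+S^{10}}\le e^{-S}$. By \eqref{monotone},
\[
|f|\le\delta:=F_{\ba}(s)+e^{-S}\qquad\text{on }[0,\rho]^k.
\]

In the disc $|\epsilon|<\rho$ slit along $[0,\rho]$, the harmonic measure of the
circle is
\[
\frac2\pi\arg\frac{1+\sqrt{\epsilon/\rho}}{1-\sqrt{\epsilon/\rho}}
\le2\sqrt{|\epsilon|/\rho},
\]
where the root lies in the upper half-plane. For $|\epsilon|\le4/r_2$, this is at
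most $\gamma:=8S^{-24}$. Let $M_j$ be the supremum of $|f|$ when the first $j$
variables are complex of modulus at most $4/r_2$, and the others lie in
$[0,\rho]$. The two-constants theorem, applied in the $j$-th variable, gives
$M_j\le M_{j-1}^{1-\gamma}M^\gamma$. Since $M_0\le\delta$, we find that
$M_k\le\delta(M/\delta)^{k\gamma}$. Finally,
$k\gamma\log(M/\delta)\le32S^{-3}\le1$, so $M_k\le e\delta$. The lemma follows
from \eqref{tails}.
\end{proof}

\begin{prop}\label{stable}
For each $B\ge1$ there is a constant $C_B$ such that the following holds. Let
$\ba\in\Omega$, $0<\epsilon\le1/C_B$, $N=\epsilon^{-1/5}$ and
$|s|\le B\log(1/\epsilon)$. Suppose $\psi$ is holomorphic on $|z|\le N$, with
\[
\psi(0)=0,\qquad|\psi(z)|\le B\epsilon(1+|s|)(1+|z|)^4.
\]
Then $|\D_N[\Phi_se^\psi]-F_{\ba}(s)|\le C_B\epsilon$.
\end{prop}

\begin{proof}
In this proof constants may depend on $B$. For small $\epsilon$, we have
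$|\psi|\le1$ on $|z|\le N$, and $N$ exceeds any fixed power of $2+|s|$. By
\eqref{decay} and Lemma \ref{tame}, $|\D_N[\Phi_s]-F_{\ba}(s)|\le e^{-N}$. It
therefore suffices to compare $\D_N[\Phi_se^\psi]$ with $\D_N[\Phi_s]$. Let
$S_B\ge S_0$ be a large constant.

Suppose $s\ge-S_B$. By \eqref{decay}, the factor $e^\psi$ changes the measures by
at most $C\epsilon(1+|s|)e^{-s/4}\le C\epsilon$ in total variation. Lemma
\ref{tame} with $S=S_B$ then gives the claim.

Suppose instead that $s=-S<-S_B$. For $\tau\in\mathbb C$, let $\phi(\tau)$ be
\eqref{D} for the measures with densities
\[
\Phi_s^{\pm1}e^{\pm\tau\psi}\quad\text{on }|z|\le r_1,\qquad
\Phi_s^{\pm1}\big(1+\tau(e^{\pm\psi}-1)\big)\quad\text{on }r_1<|z|\le N
\]
with respect to $dz/2\pi\ii$, with upper signs on $\W$ and lower signs on $\V$.
Then $\phi$ is entire, $\phi(0)=\D_N[\Phi_s]$ and $\phi(1)=\D_N[\Phi_se^\psi]$.

Let $\tau_0=\epsilon^{-1}r_2^{-5}\ge1$, and take $|\tau|\le\tau_0$. Then
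$|\tau\psi|\le1$ on $|z|\le r_2$, and $|\tau(e^{\pm\psi}-1)|\le(1+|z|)^4$ on
$|z|\le N$. So the parts of the measures outside $|z|\le r_1$ have total
variation at most $e^{-r_1}$. Lemmas \ref{tame} and \ref{harnack} give
\[
|\phi(\tau)|\le|\D_{r_1}[\Phi_se^{\tau\psi}]|+e^{S^{10}-r_1}\le Ce^{-cS}.
\]
By the Schwarz lemma,
$|\phi(1)-\phi(0)|\le Ce^{-cS}/\tau_0=C\epsilon S^{350}e^{-cS}\le C\epsilon$.
\end{proof}

\begin{cor}\label{lipschitz}
For $\ba\in\Omega$ and $s,s'\in\mathbb R$, we have
$|F_{\ba}(s)-F_{\ba}(s')|\le C|s-s'|$ and $|F_{\ba}(s)-F_{\TW}(s)|\le Ca_1$.
\end{cor}

\begin{proof}
For the first bound, let $\epsilon$ be small in terms of $s$. Apply Proposition
\ref{stable} at $s$ with $\psi=-\epsilon z$, and at $s+\epsilon$ with $\psi=0$.
This gives $F_{\ba}(s+\epsilon)-F_{\ba}(s)\le C\epsilon$.

For the second, we may assume that $\epsilon=a_1$ is small and positive. The
function $\psi=\log\Phi_{\ba}-z^3/3$ satisfies
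$|\psi|\le\sum a_j^4|z|^4\le a_1|z|^4$ on $|z|\le1/(2a_1)$. Apply the proposition
to $\mathbf0$ with this $\psi$, and to $\ba$ with $\psi=0$. This covers
$|s|\le B\log(1/a_1)$. For a large absolute $B$, the other values of $s$ are
covered by \eqref{tails}.
\end{proof}

\section{Asymptotic Analysis}\label{Analysis}

We return to the Schur measure of Section \ref{Schur}, at a point that is not
frozen. The purpose of this section is to prove the following estimate.

\begin{prop}\label{edge}
We have $\ba\in\Omega$, and $|\PP[X>u]-F_{\ba}((\mu-u)/\sigma)|\le C/\sigma$ for
all $u\in\mathbb R$.
\end{prop}

\subsection{An Exponential Form for the Integrand}

Write the argument of $g$ as $z_*\omega$, and put
\[
y=\omega-1,\quad p=\frac{z_*}{1+z_*},\quad p'=\frac{z_*}{\kappa+z_*},\quad
\rho_i=\sigma a_i,\quad\zeta=\frac y{1+py}.
\]
Let $G(y)=\log\big(\omega^\mu g(z_*\omega)/g(z_*)\big)$, with $G(0)=0$. Define
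\[
\gamma_0=p-p',\quad\nu_0=xp'(p-p')(1-p');\qquad
\gamma_i=p+\rho_i,\quad\nu_i=\rho_i(\rho_i+p)(\rho_i+1)\quad(i\ge1).
\]
All of these numbers are nonnegative.

\begin{lem}\label{exponent}
We have $\sum_{i\ge0}\nu_i=\sigma^3$ and
\begin{equation}\label{G}
\frac{dG}{d\log\omega}=\zeta^2\sum_{i\ge0}\frac{\nu_i}{1-\gamma_i\zeta}.
\end{equation}
Moreover, $\ba\in\Omega$, and $G(y)-\log\Phi_{\ba}(\sigma y)$ extends
holomorphically to $|y|\le1/2$, where it is bounded by $C\sigma^3|y|^4$.
\end{lem}

\begin{proof}
The left side of \eqref{G} is $\mu-\M(z_*\omega)$. In the variable $\zeta$,
\[
\M(z_*\omega)=\big(1+(1-p)\zeta\big)\Big(tp-\frac{xp'}{1-\gamma_0\zeta}
-\sum_{i\ge1}\frac{\rho_i}{1-\gamma_i\zeta}\Big).
\]
Insert the identity
\[
\frac{1+(1-p)\zeta}{1-\gamma\zeta}
=1+(1-p+\gamma)\zeta+\frac{\gamma(1-p+\gamma)\zeta^2}{1-\gamma\zeta}.
\]
The constant and linear terms of $\mu-\M$ cancel, because $\M(z_*)=\mu$ and
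$\M'(z_*)=0$. This gives \eqref{G}. Comparing the coefficients of $\zeta^2$ gives
$\sum\nu_i=\sigma^3$. Since $\rho_i^3\le\nu_i$, we get $\ba\in\Omega$.

Let $Q(y)=(1+y)(1+py)$. By \eqref{G}, the derivative of
$G(y)-\log\Phi_{\ba}(\sigma y)$ is $y^2$ times
\[
\nu_0\Big(\frac1{Q(y)(1+p'y)}-1\Big)+\sum_{i\ge1}
\Big(\frac{\nu_i-\rho_i^3Q(y)}{Q(y)(1-\rho_iy)}-(\nu_i-\rho_i^3)\Big).
\]
The poles at $1/\rho_i$ cancel, since
$\nu_i-\rho_i^3Q(y)=(1-\rho_iy)(\nu_i-\rho_i^3+p\rho_i^2y)$. Also
$p\rho_i^2\le\nu_i$. So the $i$-th term is at most $C\nu_i|y|$ on $|y|\le1/2$,
for every $i\ge0$. Summing and integrating completes the proof.
\end{proof}

\subsection{Choosing the Contours}

From now on we assume that $\sigma$ is large, since otherwise Proposition
\ref{edge} is trivial. We put $z=\sigma y$.

\begin{lem}\label{contours}
There are an absolute constant $r_0\in(0,1/4)$ and contours $\W',\V'$, admissible
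for Lemma \ref{determinant} in the variable $z_*\omega$, with the following
properties. Upper signs refer to $\W'$ and lower signs to $\V'$.
\begin{enumerate}
\item In the $z$-plane, each contour consists of a near part and a far part. The
near parts are the portions of $\W$ and $\V$ in $|z|\le r_0\sigma$. On them,
$\pm\Re G\le C-c|z|^2$.
\item On the far parts, $\pm\Re G\le-c\sigma^2(1+|\log|\omega||)$. On the upper
half of each, $\log|\omega|$ and $\arg\omega$ are monotone.
\item The distance between $\W'$ and $\V'$ in the $z$-plane is at least $2/5$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct the upper halves, and reflect them in the real axis. For
$\Im\omega>0$, let
\[
\vartheta=\arg\zeta=\arg(\omega-1)-\arg(\omega-\omega_*)\in(0,\pi),\qquad
\omega_*=-1/z_*.
\]
This angle decreases along rays from the origin, since
\begin{equation}\label{barrier}
\frac{\partial\vartheta}{\partial\log|\omega|}
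=\Im\Big(\frac1{\omega-1}-\frac{\omega_*}{\omega-\omega_*}\Big)<0.
\end{equation}
Consider a curve in the $\log\omega$-plane, with arclength $l$ and direction
$e^{\ii\varphi}$. By \eqref{G},
\begin{equation}\label{phase}
\frac{d\Re G}{dl}=\sum_{i\ge0}\frac{\nu_i|\zeta|^2}{|1-\gamma_i\zeta|}
\cos(\varphi+2\vartheta+\alpha_i),\qquad
\alpha_i=-\arg(1-\gamma_i\zeta)\in[0,\pi-\vartheta].
\end{equation}
Since $\gamma_i\le1+\sigma\le2\sigma$, the total weight in \eqref{phase} satisfies
\begin{equation}\label{weight}
\Sigma:=\sum_{i\ge0}\frac{\nu_i|\zeta|^2}{|1-\gamma_i\zeta|}
\ge\frac{\sigma^3|\zeta|^2}{1+2\sigma|\zeta|}.
\end{equation}

\emph{The near parts.} On a ray $\arg y=\alpha$ with $|y|\le r_0$, both $\varphi$
and $\vartheta$ equal $\alpha+O(r_0)$. Up to $O(r_0)$, the phases in
\eqref{phase} lie in $[3\pi/5,7\pi/5]$ for $\alpha=\pi/5$, and in $[2\pi,7\pi/3]$
for $\alpha=2\pi/3$. For small $r_0$, the cosines are therefore at most $-1/4$ in
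the first case, and at least $1/4$ in the second. Integrating \eqref{weight} from
$y=0$ gives $\pm\Re G\le-c|z|^2$ on the rays, for $1/2\le|z|\le r_0\sigma$. On
the arcs $|z|=1/2$, $G$ is bounded by Lemma \ref{exponent}.

\emph{The far part of $\W'$.} Starting from $y=r_0e^{\pi\ii/5}$, follow the
direction field
\[
\varphi=\frac\pi2-\frac{3\vartheta}2.
\]
Initially $\vartheta<\pi/3$. Where $\vartheta=\pi/3$, the field points radially
outward, so by \eqref{barrier} we keep $\vartheta<\pi/3$. Thus
$0<\varphi<\pi/2$, and both $|\omega|$ and $\arg\omega$ increase. If the curve
had infinite length, we would have $|\omega|\to\infty$, hence $\vartheta\to0$ and
$\varphi\to\pi/2$. This is impossible while $\arg\omega<\pi$. So the curve
reaches the negative real axis in finite length.

Its endpoint lies to the left of $\omega_*$. Otherwise $|\omega|<|\omega_*|$
along the curve, so $\arg(\omega-\omega_*)<\pi/2$. Since $\arg(\omega-1)\to\pi$
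at the endpoint, this would contradict $\vartheta<\pi/3$.

The phases in \eqref{phase} lie in
$[\pi/2+\vartheta/2,\,3\pi/2-\vartheta/2]$. Hence
\[
-\frac{d\Re G}{dl}\ge\Sigma\sin\frac\vartheta2
\ge\frac\Sigma3\sin\frac{3\vartheta}2=\frac\Sigma3\,\frac{d\log|\omega|}{dl}.
\]

\emph{The far part of $\V'$.} Put $\vartheta'=\pi-\vartheta$. Starting from
$y=r_0e^{2\pi\ii/3}$, follow the direction field
\[
\varphi=\frac\pi2+\frac{3\vartheta'}4.
\]
Initially $\vartheta>\pi/3$. Where $\vartheta=\pi/3$, the field points radially
inward, so we keep $\vartheta>\pi/3$. Thus $|\omega|$ decreases and $\arg\omega$
increases. As $\omega\to0$, we have $\vartheta'\to0$ and $\varphi\to\pi/2$. So
this curve also reaches the negative real axis in finite length. Its endpoint
lies in $[\omega_*,0)$, because $\vartheta\to0$ at real points to the left of
$\omega_*$. (The point $\omega_*$ is a zero of $1/g$, so it is allowed.)

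The phases lie in $5\pi/2-[\vartheta'/4,\,5\vartheta'/4]$, and
$\vartheta'<2\pi/3$. Hence
\[
\frac{d\Re G}{dl}\ge\Sigma\sin\frac{\vartheta'}4
\ge\frac\Sigma3\sin\frac{3\vartheta'}4=-\frac\Sigma3\,\frac{d\log|\omega|}{dl}.
\]

\emph{Conclusion.} On both far parts $|\log|\omega||\ge c$, and so
$|\zeta|\ge|\omega-1|/\max(1,|\omega|)\ge c$. Therefore $\Sigma\ge c\sigma^2$
there. At their starting points, $\pm\Re G\le-c\sigma^2$. This proves the second
property. The third holds because $|\omega|\ge1+2/(5\sigma)$ on $\W'$, and
$|\omega|<1$ on $\V'$.

Since $\arg\omega$ increases along both contours, they are simple closed curves
around $\omega=0$, with $\V'$ inside $\W'$. The contour $\V'$ does not enclose
$\kappa\omega_*$. The contour $\W'$ encloses $\omega_*$, and it meets the
positive $\omega$-axis only at $z=1/2$. The points of $\mathcal B$ lie at
$z=1/a_i\ge1$, outside $\W'$. So the contours are admissible.
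\end{proof}

\subsection{Proof of Proposition \ref{edge}}

Fix a large absolute constant $B$. Let $n$ be an integer such that
$s=(\mu-n)/\sigma$ satisfies $|s|\le B\log\sigma$. By Lemma \ref{determinant},
$\PP[X\ge n]=\D[h]$ over $\W'$ and $\V'$, where
\[
h(z)=e^{G(z/\sigma)}(1+z/\sigma)^{-s\sigma}.
\]
By Lemma \ref{exponent}, on $|z|\le\sigma/2$ we have $h=\Phi_se^\psi$, with $\psi$
holomorphic and
\[
|\psi(z)|\le C\sigma^{-1}\big(|z|^4+|s||z|^2\big).
\]

Let $N=\sigma^{1/5}$. On the near parts, $|h|^{\pm1}\le Ce^{2|s||z|-c|z|^2}$. On
the far parts,
\[
|h|^{\pm1}\le e^{-c\sigma^2(1+|\log|\omega||)},\qquad
|dz|\le\sigma|\omega|\big(|d\log|\omega||+|d\arg\omega|\big),
\]
where the first bound uses $|s|\sigma=o(\sigma^2)$. By the monotonicity in Lemma
\ref{contours}, the far parts have total mass at most $e^{-c\sigma^2}$. So
outside $|z|\le N$, both measures have total variation at most $e^{-N}$. Inside,
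they are $S$-tame for $S=S_0+|s|$. Lemma \ref{tame} gives
\[
\big|\PP[X\ge n]-\D_N[\Phi_se^\psi]\big|\le e^{S^{10}-N}\le\sigma^{-1}.
\]
Proposition \ref{stable}, with $\epsilon=1/\sigma$, now yields
$|\PP[X\ge n]-F_{\ba}(s)|\le C/\sigma$.

By \eqref{tails}, we may choose $B$ so that $F_{\ba}$ is within $C/\sigma$ of $0$
and of $1$ at the two ends of this range. The bound then extends to all integers
$n$ by monotonicity. It extends to all real $u$ by Corollary \ref{lipschitz}.
\qed

\section{Proofs of the Main Results}\label{Proofs}

\subsection{Proof of Theorem \ref{main}}

We begin with the six-vertex model. The argument is a quantitative form of the
asymptotic equivalence in \cite[Section 5]{B}. Let $U_0,U_1,\dots$ be independent
of each other and of $H$ and $\lambda$, with $\PP[U_k>u]=(1+q^{-u})^{-1}$. Put
$Y=\min_{k\ge0}(k+U_k)$. The left side of \eqref{match} is $\PP[H+Y>u]$. Since
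$X\in\mathcal X\subseteq X+\mathbb Z_{\ge0}$, that identity gives
\begin{equation}\label{sandwich}
\PP[X+Y>u]\le\PP[H+Y>u]\le\PP[X+U_0>u].
\end{equation}
For $u\ge0$, we have $\PP[U_0>u]\le q^u$ and $\PP[Y\le-u]\le q^u/(1-q)$. As
$Y\le U_0$, both $\EE|Y|$ and $\EE|U_0|$ are at most $CK_q$.

Write $\mathcal F(u)=F_{\ba}((\mu-u)/\sigma)$. By Corollary \ref{lipschitz}, this
function is $(C/\sigma)$-Lipschitz. Proposition \ref{edge} and \eqref{sandwich}
therefore give
\[
\sup_u\big|\PP[H+Y>u]-\mathcal F(u)\big|\le\Delta:=CK_q/\sigma.
\]
It remains to remove $Y$. Choose $d=CK_q$ with $d\ge2\EE|Y|$, so that
$\PP[|Y|\le d]\ge1/2$. For every $u$,
\[
\PP[|H-u|\le d]\le2\,\PP[|H+Y-u|\le2d]\le C\Delta.
\]
Conditioning on $Y$, we obtain
\[
\big|\PP[H+Y>u]-\PP[H>u]\big|\le\PP\big[|H-u|\le|Y|\big]
\le C\Delta\,(1+\EE|Y|/d)\le C\Delta.
\]
Since $\mathcal F$ is continuous, this proves the upper bound.

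For the ASEP, set $\delta_1=\varepsilon L$, $\delta_2=\varepsilon R$ and
$t'=\lfloor t/\varepsilon\rfloor$. Neither $q$ nor the initial data depends on
$\varepsilon$. By \cite[Corollary 4]{A},
$\PP[\mathfrak H(x+t',t')\ge r]\to\PP[J_t(x)\ge r]$ as $\varepsilon\to0$, for
every $r\in\mathbb R$. Since $t'(\kappa-1)\to t$, the six-vertex function $\M$ at
$(x+t',t')$ converges to the ASEP function $\M$, along with its derivatives.
Hence $z_*$, $\mu$, $\sigma$ and $\ba$ converge, and the limiting $\ba$ lies in
$\Omega$. The constant $C$ is absolute, so the upper bound passes to the limit.

For the lower bound, use \eqref{tails} to find an absolute $s_0$ with
$F_{\ba}(s_0)-F_{\ba}(-s_0)\ge1/2$. Since $H$ is an integer, $[-s_0,s_0]$ splits
into at most $2s_0\sigma+2$ intervals, inside each of which the distribution
function of $(\mu-H)/\sigma$ is constant. On one of them, the continuous function
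$F_{\ba}$ increases by at least $1/(4s_0\sigma+4)$. \qed

\subsection{Proof of Corollary \ref{fixed}}

In part 1, we have $z_\eta<\beta$, and $\M=T\M_\eta+O(1)$ on a complex
neighborhood of $z_\eta$. Hence $\mu=\mu_\eta T+O(1)$,
$\sigma=f_\eta T^{1/3}(1+O(T^{-1}))$ and $a_1=O(T^{-1/3})$. The claim follows
from Theorem \ref{main}, Corollary \ref{lipschitz} and \eqref{tails}.

In the other two parts we rescale $\M$. The limits below are locally uniform
limits of holomorphic functions, so the critical point and the derivatives there
also converge.

For part 2, put $\lambda_T=f_\theta T^{1/3}$ and $z=z_\eta(1+u/\lambda_T)$. Then
\[
\frac{\M(z)-\mu_\eta T}{\lambda_T}\longrightarrow-u^2+\sum_{j=1}^m\frac1{u+c_j},
\qquad u<-\max_jc_j.
\]
Let $\mu_*$ be the maximum of this function, attained at $u_*$. Put
$\varsigma^3=1+\sum_j|u_*+c_j|^{-3}$. Then $\sigma/\lambda_T\to\varsigma$, and
the nonzero entries of the limit of $\ba$ are the $(\varsigma|u_*+c_j|)^{-1}$.
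For this limit, $\tau=\varsigma^{-3}$ and $\mathsf p_2=-2u_*\varsigma^{-2}$. So
\eqref{bbp} reads $F_{\ba}(s)=F_{\mathrm{BBP};\mathbf c}(\varsigma s-\mu_*)$,
which gives the claim.

For part 3, put $\lambda_T=f'_\eta T^{1/2}$, $z=\beta(1-u/\lambda_T)$ and
$e_j=f'_\eta d_j/\chi$. Then
\[
\frac{\M(z)-\mu'_\eta T}{\lambda_T}\longrightarrow-u-\sum_{j=1}^r\frac1{u+e_j},
\qquad u>-\min_je_j.
\]
The maximum $\mu_*$ is attained at the point $u_*$ where
$\sum_j(u_*+e_j)^{-2}=1$. Put $\varsigma^3=\sum_j(u_*+e_j)^{-3}$. Then
$\sigma/\lambda_T\to\varsigma$, and the nonzero entries of the limit of $\ba$ are
the $(\varsigma(u_*+e_j))^{-1}$. For this limit, $\mathsf p_3=1$,
$\mathsf p_2=\varsigma^{-2}$ and $\varsigma\mathsf p_1=-\mu_*-u_*$. If $Z$ is the
variable \eqref{gue}, then $(\mu'_\eta T-H_T)/\lambda_T$ converges in law to
\[
\varsigma Z-\mu_*=\lambda_{\max}\big(\mathbf G_r-\diag(e_1,\dots,e_r)\big).
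\]
This completes the proof. \qed

\subsection{Proof of Corollary \ref{growing}}

Tightness and the form of the limits follow from Theorem \ref{main}, Proposition
\ref{properties} and the compactness of $\Omega$. Each $\ba\in\Omega_0$ arises:
take $e_j=\mathsf p_2^{1/2}/a_j$ in the proof of part 3 above, so that $u_*=0$.
Since $\Omega_0$ is dense, a diagonal argument yields every $\ba\in\Omega$.

Part 2 follows from Theorem \ref{main} and Corollary \ref{lipschitz}. If the
densities are equal, then $a_1=\cdots=a_m$, and so $ma_1^3\le1$.

For part 3, put $z=\beta(1-u\,m^{1/2}/(f'_\eta T^{1/2}))$. Then
\[
\frac{\M(z)-\mu'_\eta T}{f'_\eta(mT)^{1/2}}\longrightarrow-u-\frac1u,
\]
because all other contributions to $\M$ are $O(m)$. The maximum is at $u=1$. This
gives the stated $\mu$ and $\sigma$, and part 2 applies. \qed

\subsection{Proof of Theorem \ref{process}}

We show that the fluctuations are carried from the initial data along
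characteristics. For the ASEP with product initial data, this phenomenon goes
back to Ferrari and Fontes \cite{FF}. We use a one-sided bound together with the
equality of limit laws, as in \cite{CFP,ACH2}.

Let $A_j(n)$ count the paths emitted by the $j$-th auxiliary column in the first
$n$ rows, and put $A_0(n)=n$. Mark the vertices independently with probability
$b$, and let $S_j(n)$ count the marks in the first $n$ rows of column $j$. We can
realize the columns as follows. Unmarked vertices emit nothing. A marked vertex
emits a path, unless none arrives from the left and it \emph{refuses}. It does so
with probability $q^k$, where $k$ paths arrive from below.

With probability tending to $1$, no refusal in the first $O(T)$ rows has
$k>T^{1/4}$. On this event,
\[
0\le\min_{0\le i\le n}\big(A_{j-1}(i)+S_j(n)-S_j(i)\big)-A_j(n)\le T^{1/4}.
\]
The left inequality holds because $A_j\le A_{j-1}$ and only marked vertices emit.
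For the right one, take $i$ to be the row of the last refusal, or $0$ if there is
none. Since $A_1=S_1$, Donsker's theorem shows that the process
\[
Z^0_T(u)=(\chi T)^{-1/2}\big(buT-A_m(\lfloor uT\rfloor)\big)
\]
converges to $\mathcal L(u)$.

Fix $(x,t)$, and put $u=u(x,t)$ and $n=\lfloor uT\rfloor$. Let $Z_T$ be the
normalized current in the theorem. Consider three initial configurations, indexed
by the rows $i$. The first is the given one. The second agrees with it for
$i\le n$, and is full for $i>n$. The third is empty for $i\le n$, and is full for
$i>n$.

Run all three with the same randomness: the same clocks for the ASEP, or the same
decisions for lone paths in the six-vertex model. This coupling preserves
inclusion of configurations. The second configuration contains the other two, and
it exceeds the third by $A_m(n)$ particles. So the current $H''$ of the third
satisfies
\[
H_T(x,t)\le A_m(n)+H''.
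\]

Now $H''$ is a current under step initial data, at a point within $O(1)$ of
$T(x+u,t)$ for the ASEP, and of $T(x,t-u)$ for the six-vertex model. Both points
have direction $\theta$, so their critical point is $\beta+O(T^{-1})$. By Theorem
\ref{main}, $H''=(t\mu'_{x/t}-bu)T+O(T^{1/3})$ in probability. Hence
$Z_T\ge Z^0_T(u)-o(1)$ in probability.

By part 3 of Corollary \ref{fixed}, $Z_T$ converges in law to
$u^{1/2}\lambda_{\max}(\mathbf G_m)$. So does $Z_T^0(u)$, because
$A_m(n)=\mathfrak H(0,n)$. Any joint subsequential limit is thus an ordered pair
of variables with the same law, and these must coincide. Therefore
$Z_T-Z^0_T(u)\to0$ in probability for each $(x,t)$, which proves the theorem.
\qed

\appendix

\section{Fredholm Determinants}\label{Fredholm}

Here we prove Lemma \ref{tame}. Let $M=e^{2S^3}$ and $r=4S^3$. For
$|\tau|\le(\epsilon M)^{-1}$, put
\[
\tilde{\mathfrak m}=|\mathfrak m+\tau\mathfrak m'|,\qquad
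\tilde{\mathfrak n}=|\mathfrak n+\tau\mathfrak n'|,\qquad
\phi(\tau)=\D(\mathfrak m+\tau\mathfrak m',\mathfrak n+\tau\mathfrak n').
\]
Let $\W_r$ and $\V_r$ be the parts of $\W$ and $\V$ in $|z|\le r$. The measures
$\tilde{\mathfrak m}$ and $\tilde{\mathfrak n}$ have mass at most $M$. Their
masses off $\W_r$ and $\V_r$, respectively, are at most $2/M$.

Let $\mathcal T:L^2(\tilde{\mathfrak n})\to L^2(\tilde{\mathfrak m})$ have kernel
$(w-v)^{-1}$ and singular values $s_j$. Then $s_1\le4M$. Taking absolute values
in \eqref{D} gives
\[
|\phi(\tau)|\le\sum_{k\ge0}\|\wedge^k\mathcal T\|_{\mathrm{HS}}^2
=\prod_{j\ge1}(1+s_j^2).
\]
Define
\[
\Theta(w,v)=\frac{w-1}{w+1}\cdot\frac{v+1}{v-1},\qquad\text{so that}\qquad
\frac{1-\Theta}{w-v}=\frac2{(w+1)(1-v)}.
\]
The operator $\mathcal T_n$ with kernel
$\mathbf 1_{\W_r\times\V_r}\,(1-\Theta^n)/(w-v)$ therefore has rank at most $n$.
On $\W_r\times\V_r$, we have
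\[
|\Theta|^2\le\Big|\frac{w-1}{w+1}\Big|^2=1-\frac{4\Re w}{|w+1|^2}\le e^{-c/r}.
\]
It follows that
$\|\mathcal T-\mathcal T_n\|_{\mathrm{HS}}^2\le16(M^2e^{-cn/r}+4)$, which is at
most $80$ for some $n\le CS^6$. Since
$\sum_{j>n}s_j^2\le\|\mathcal T-\mathcal T_n\|_{\mathrm{HS}}^2$, we obtain
\[
\log|\phi(\tau)|\le n\log(1+16M^2)+80\le CS^9.
\]
Taking $\tau=0$ proves the first claim. The function $\phi$ is entire, and
$(\epsilon M)^{-1}\ge1$. So the Schwarz lemma gives
$|\phi(1)-\phi(0)|\le2\epsilon Me^{CS^9}\le\epsilon\,e^{S^{10}}$. \qed

\begin{thebibliography}{99}

\bibitem{A} A. Aggarwal, Convergence of the stochastic six-vertex model to the
ASEP, \emph{Math. Phys. Anal. Geom.} 20 (2017), Paper No. 3.

\bibitem{AB} A. Aggarwal and A. Borodin, Phase transitions in the ASEP and
stochastic six-vertex model, arXiv:1607.08684.

\bibitem{ACH1} A. Aggarwal, I. Corwin and M. Hegde, Scaling limit of the colored
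ASEP and stochastic six-vertex models, arXiv:2403.01341.

\bibitem{ACH2} A. Aggarwal, I. Corwin and M. Hegde, KPZ fixed point convergence
of the ASEP and stochastic six-vertex models, arXiv:2412.18117.

\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e, Phase transition of the
largest eigenvalue for nonnull complex sample covariance matrices,
\emph{Ann. Probab.} 33 (2005).

\bibitem{BJ} J. Baik and R. Jenkins, Limiting distribution of maximal crossing
and nesting of Poissonized random matchings, \emph{Ann. Probab.} 41 (2013).

\bibitem{Bo} F. Bornemann, Asymptotic expansions relating to the distribution of
the length of longest increasing subsequences, arXiv:2301.02022.

\bibitem{B} A. Borodin, Stochastic higher spin six vertex model and Macdonald
measures, arXiv:1608.01553.

\bibitem{BCG} A. Borodin, I. Corwin and V. Gorin, Stochastic six-vertex model,
\emph{Duke Math. J.} 165 (2016).

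\bibitem{BP} A. Borodin and S. P\'ech\'e, Airy kernel with two sets of parameters
in directed percolation and random matrix theory, \emph{J. Stat. Phys.} 132
(2008).

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, A new
approach to strong convergence, arXiv:2405.16026.

\bibitem{CFP} I. Corwin, P. L. Ferrari and S. P\'ech\'e, Universality of slow
decorrelation in KPZ growth, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48
(2012).

\bibitem{D} E. Dimitrov, Airy wanderer line ensembles, arXiv:2408.08445.

\bibitem{EK} N. El Karoui, A rate of convergence result for the largest
eigenvalue of complex white Wishart matrices, \emph{Ann. Probab.} 34 (2006).

\bibitem{FF} P. A. Ferrari and L. R. G. Fontes, Current fluctuations for the
asymmetric simple exclusion process, \emph{Ann. Probab.} 22 (1994).

\bibitem{J} K. Johansson, Universality of the local spacing distribution in
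certain ensembles of Hermitian Wigner matrices, \emph{Comm. Math. Phys.} 215
(2001).

\bibitem{OY} N. O'Connell and M. Yor, A representation for non-colliding random
walks, \emph{Electron. Commun. Probab.} 7 (2002).

\bibitem{O} A. Okounkov, Infinite wedge and random partitions,
\emph{Selecta Math.} 7 (2001).

\bibitem{P} S. P\'ech\'e, The largest eigenvalue of small rank perturbations of
Hermitian random matrices, \emph{Probab. Theory Related Fields} 134 (2006).

\bibitem{Pr} A. Pr\'ekopa, On logarithmic concave measures and functions,
\emph{Acta Sci. Math. (Szeged)} 34 (1973).

\bibitem{TW1} C. A. Tracy and H. Widom, Asymptotics in ASEP with step initial
condition, \emph{Comm. Math. Phys.} 290 (2009).

\bibitem{TW2} C. A. Tracy and H. Widom, On ASEP with step Bernoulli initial
condition, \emph{J. Stat. Phys.} 137 (2009).

\end{thebibliography}

\end{document}
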